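\documentclass[a4paper]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{rem}[thm]{Remark}
\newcommand{\ve}{\varepsilon}
\newcommand{\bT}{\mathbb T}
\newcommand{\bR}{\mathbb R}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\bF}{\mathbb F}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cO}{\mathcal O}
\newcommand{\cY}{\mathcal Y}
\newcommand{\sD}{\mathsf D}
\newcommand{\ii}{\mathrm i}
\newcommand{\rin}{\rho_{\mathrm{in}}}

\begin{document}
\title[The heat equation for fast-slow chains]{The heat equation for chains of fast-slow partially hyperbolic maps at fixed coupling}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
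We study smooth deterministic chains in which expanding circle maps exchange a conserved quantity between neighboring sites and depend in turn on that quantity. The coupling $\ve$ is small but fixed, while the number $N$ of sites diverges. We prove decay of correlations at rate $\ve^2N^{-2}$, convergence of the Green--Kubo formula, a hydrodynamic limit to a nonlinear heat equation, and a central limit theorem for the equilibrium fluctuations. As $\ve\to0$, the diffusivity is asymptotic to the one predicted by the weak coupling limit. The main tool is a Lasota--Yorke inequality, uniform in $N$, in which the weak norm is replaced by the loss of $L^2$ norm.
\end{abstract}
\maketitle

\section{Introduction}

This paper concerns chains of fast-slow maps of the kind analyzed by De Simoi and Liverani in \cite{DL18}. Each bond of the chain carries an expanding circle map, which moves an amount of order $\ve$ of a conserved quantity between the two ends of the bond. We fix $\ve$, let the number $N$ of sites diverge, and show that on the time scale $N^2$ the conserved quantity follows the equation $\partial_t\rho=\partial_y(D_\ve(\rho)\partial_y\rho)$.

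Fast-slow systems with few degrees of freedom satisfy precise limit theorems \cite{Do05,DL18}, and much is known on their long time behavior \cite{DL16,CL,DFF,CF}. A main motivation for this theory, explained in \cite{Li}, is the derivation of the heat equation from deterministic dynamics. Extended systems have been approached in three ways.

The first is to send $\ve$ to zero at fixed $N$. For weakly coupled geodesic flows, Dolgopyat and Liverani \cite{DoL} obtained in this way a stochastic dynamics of Ginzburg--Landau type. That such a limit gives the leading order of the true diffusivity is supported by a formal computation \cite{BHLLO}. The second is to take both limits together. Canestrari, Liverani and Olla \cite{CLO} derived the linear heat equation for the expected energy of a harmonic chain under an external chaotic force, when the ratio of the time scales is at most $N^{-\alpha}$, $\alpha>6$. They single out the case of a fixed ratio as the final objective. The third is the renormalization method of Bricmont and Kupiainen \cite{BK}. It works at fixed coupling, but the fast variables do not feel the slow ones, the averaged microscopic equation is assumed to be diffusive, and the total energy is finite, so that the density is zero.

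Here the coupling is fixed, the feedback is complete, and no diffusive term is built into the dynamics. Besides the hydrodynamic limit we obtain, for our class, the two properties that \cite[Section 4]{Li} lists as prerequisites: a convergent Green--Kubo formula and mixing on the time scale $N^2$. We also prove that the weak coupling limit gives the correct leading order of $D_\ve$. The class has its limitations. The chain is one dimensional, it preserves a Gaussian measure and, as in \cite{DL18,CLO}, the fast maps are not invertible. The mechanical models of \cite{DoL,CLO} are not covered.

The obstacle at fixed $\ve$ is that there are $N$ central directions, along which the dynamics is not isometric. Lasota--Yorke inequalities uniform in the volume are available for expanding lattices \cite{KeL}. In the central directions one needs instead the cancellations found by Dolgopyat \cite{Do98}, for instance through the transversality method of Tsujii \cite{Ts,CL}. We extract them by a single integration by parts in two variables, as in the div-curl lemma \cite{Mu}. The error is then bounded by the loss of $L^2$ norm, which can be summed over the chain.

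From this inequality we construct a corrector for the current, using Varadhan's nongradient method \cite{Va,KL}. We then compare the evolution with a local equilibrium state, as in \cite{Ya,FUY}. Since the cancellations are only available in $L^2$, a weighted $L^2$ norm takes the place of the relative entropy.

Section~\ref{s:results} states the results. Section~\ref{s:LY} proves the Lasota--Yorke inequality and Section~\ref{s:corr} constructs the corrector. Sections~\ref{s:loc}--\ref{s:many} prove the hydrodynamic limit, first on one block of time and then on many. Sections~\ref{s:clt} and~\ref{s:weak} treat fluctuations and weak coupling. The appendices contain the needed facts on Gaussian measures and on transversality.

\subsubsection*{Notation}
The letters $C,c$ denote positive constants, never depending on $N$, whose value may change from line to line. In Sections~\ref{s:corr}--\ref{s:clt} they may depend on $\ve$; elsewhere they do not. We write $\|\cdot\|$ for the $L^2$ norm on phase space, and $\langle\cdot,\cdot\rangle$, $|\cdot|_2$ for the product and norm of $L^2(\bT)$, where $\bT=\bR/\bZ$.

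\section{The system and the results}\label{s:results}

Let $a(r)=(1+r^2)^{-1/2}$ and let $\gamma_\rho$ be the normal law with mean $\rho$ and variance one. A \emph{gate} is a map of $\bT\times\bR^2$ of the form
\begin{equation}\label{e:gate}
T_\ve(x,\theta,\theta')=\big(f_\ve(x,\theta,\theta'),\,\theta-j,\,\theta'+j\big),\qquad j=\ve\,a(\theta'-\theta)\,\omega_\ve(x,\theta,\theta').
\end{equation}
On each cylinder $\{\theta+\theta'=\text{const}\}$ this is a fast-slow map as in \cite{DL18}. The factor $a$ compensates for the unboundedness of the slow variable. We assume:
\begin{itemize}
\item[(A0)] $f$ and $\omega$ are $C^4$ in $(\ve,x,\theta,\theta')\in[0,1]\times\bT\times\bR^2$. The function $\omega$ and the derivatives of $f,\omega$ of orders one to four are bounded, and $\partial_xf_0\ge\lambda>1$.
\item[(A1)] $T_\ve$ preserves $\mathrm{Leb}\otimes\gamma_0\otimes\gamma_0$ for every $\ve$.
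\end{itemize}
We call $(f_0(\cdot,\theta,\theta'),\omega_0(\cdot,\theta,\theta'))$ a \emph{frozen pair}. By (A1) the frozen maps preserve Lebesgue measure. Differentiating (A1) at $\ve=0$ shows that $a(r)e^{-r^2/4}\int\omega_0\,dx$ is independent of $r=\theta'-\theta$ on each cylinder, so $\int\omega_0\,dx=0$. Our last assumption says that $\omega_0$ is uniformly not a coboundary:
\begin{itemize}
\item[(A2)] $\sigma^2(\theta,\theta')=\int\omega_0^2\,dx+2\sum_{k\ge1}\int\omega_0\cdot\omega_0\circ f_0^k\,dx$ is bounded away from zero.
\end{itemize}

\begin{rem}\label{r:ex}
Every smooth family of frozen pairs with these properties and with bounded derivatives comes from a gate. Indeed, with $\partial=\partial_{\theta'}-\partial_\theta$, the flow of
\[
a\omega_0\,\partial-\Big(\int_0^x(\partial-r)(a\omega_0)\,dx\Big)\partial_x
\]
preserves the measure in \textup{(A1)}, and one composes its time $\ve$ map with $(f_0,\theta,\theta')$. An example is $f_0=2x+\sin\theta$, $\omega_0=(2+\tanh(\theta+\theta'))\cos2\pi x$.
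\end{rem}

Let $N$ be even and large. Each site $i\in\bZ/N\bZ$ carries $\theta_i\in\bR$, and the bond $b$, joining $b$ and $b+1$, carries $x_b\in\bT$. Let $T_b$ be the gate acting on $(x_b,\theta_b,\theta_{b+1})$. The dynamics consists of two \emph{layers} of commuting gates:
\[
F=\prod_{b\text{ odd}}T_b\;\circ\prod_{b\text{ even}}T_b .
\]
It preserves $\sum_i\theta_i$ and the measures $\mu_\rho=(\mathrm{Leb}\otimes\gamma_\rho)^{\otimes N}$. We put $\mu=\mu_0$ and
\begin{gather*}
r_b=\theta_{b+1}-\theta_b,\qquad a_b=a(r_b),\qquad\partial_b=\partial_{\theta_{b+1}}-\partial_{\theta_b},\\
X_b=\partial_{x_b},\qquad Y_b=\ve a_b\partial_b,\qquad\nabla_b=(X_b,Y_b),\qquad\|\nabla u\|^2=\sum_b\|\nabla_bu\|^2,
\end{gather*}
the norms being those of $L^2(\mu)$. A function is \emph{regular} if it is $C^1$ and grows at most exponentially, together with its derivatives.

In the four theorems below, (A0)--(A2) hold and $0<\ve\le\ve_0$, where $\ve_0>0$ depends only on the family of gates.

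\subsection{Decay of correlations}
Let $E$ be the conditional expectation, under $\mu$, given $\sum_i\theta_i$.

\begin{thm}\label{t:mix}
For all regular $u$, all $v\in L^2(\mu)$ and all $k\ge0$,
\[
|\mu(u\cdot v\circ F^k)-\mu(Eu\cdot Ev)|\le Ce^{-c\,\ve^2k/N^2}(\|u\|+\|\nabla u\|)\,\|v\|,
\]
with $C,c$ independent of $N$ and $\ve$.
\end{thm}

The proof is in Section~\ref{s:LY}. By Theorems~\ref{t:GK} and~\ref{t:clt}, the order $\ve^2/N^2$ cannot be improved.

\subsection{The Green--Kubo formula}
In analogy with \cite{DoL}, one expects that for fixed $N$ and $\ve\to0$ the slow variables approach, on the time scale $\ve^{-2}$, the diffusion generated by $-\frac12\sum_b\partial_b^*a_b^2\sigma^2(\theta_b,\theta_{b+1})\partial_b$. We do not use this. Varadhan's formula \cite{Va} for the diffusivity of that process is
\[
D_0(\rho)=\inf_g\ \tfrac12\,\mu_\rho\Big[a_0^2\,\sigma^2(\theta_0,\theta_1)\Big(1+\partial_0\sum_{i\in\bZ}g(\theta_{\cdot+i})\Big)^2\Big],
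\]
where $g$ ranges over smooth compactly supported functions of finitely many $\theta_i$. For the deterministic chain, let $\mathcal J_k$ be the sum of the currents $j$ of all the gates composing $F^k$.

\begin{thm}\label{t:GK}
The limit
\[
D_\ve(\rho)=\lim_{k\to\infty}\lim_{N\to\infty}\frac{\mu_\rho(\mathcal J_k^2)}{2kN}
\]
exists, is continuous in $\rho$, and satisfies $c\ve^2\le D_\ve\le C\ve^2$. Moreover $\ve^{-2}D_\ve(\rho)\to D_0(\rho)$ as $\ve\to0$.
\end{thm}

The proof is in Sections~\ref{s:corr} and~\ref{s:weak}. In the example of Remark~\ref{r:ex} we have $D_0(+\infty)=9D_0(-\infty)$, so $D_\ve$ is not constant for small $\ve$.

\subsection{The Law of Large Numbers}
The \emph{profile} of a configuration is the function $\pi(y)=\theta_{\lfloor Ny\rfloor}$ on $\bT$. Given $\rin:\bT\to\bR$ of bounded variation, let $\nu=\bigotimes_i(\mathrm{Leb}\otimes\gamma_{\rin(i/N)})$. The following is our main result.

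\begin{thm}\label{t:hydro}
There is $c_0>0$, independent of $\ve$, with the following property. Let $\rin$ have total variation at most $c_0/\ve$, and let $T>0$. Then
\begin{equation}\label{e:heat}
\partial_t\rho=\partial_y\big(D_\ve(\rho)\,\partial_y\rho\big),\qquad\rho_0=\rin,
\end{equation}
has a unique weak solution in $C([0,T],L^2)\cap L^2([0,T],H^1)$. For every $G\in L^2(\bT)$ and $\delta>0$ there is $c>0$ such that, for large $N$,
\[
\nu\Big(\sup_{t\le T}\big|\langle G,\ \pi\circ F^{\lfloor N^2t\rfloor}-\rho_t\rangle\big|>\delta\Big)\le e^{-cN}.
\]
\end{thm}

The proof is completed in Section~\ref{s:many}.

\begin{rem}
By the entropy inequality, convergence in probability follows for all initial laws whose entropy relative to $\nu$ is $o(N)$. The bound on the variation holds for any given profile once $\ve$ is small, independently of $N$. We expect it to be unnecessary, but our proof uses it.
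\end{rem}

\subsection{The Central Limit Theorem}
For $G\in C^\infty(\bT,\bR)$ let $\cY(G)=N^{-1/2}\sum_iG(i/N)(\theta_i-\rho)$.

\begin{thm}\label{t:clt}
Under $\mu_\rho$, the finite dimensional distributions of the field $(t,G)\mapsto\cY(G)\circ F^{\lfloor N^2t\rfloor}$ converge to those of the centered Gaussian field whose covariance at $(s,G)$, $(t,H)$ is $\langle H,e^{|t-s|D_\ve(\rho)\partial_y^2}G\rangle$.
\end{thm}

The limit is the stationary solution of the conservative stochastic heat equation. The proof is in Section~\ref{s:clt}.

\section{A Lasota--Yorke inequality uniform in the volume}\label{s:LY}

\subsection{Dirichlet forms and transfer operators}
An interval $\Lambda$ of sites \emph{carries} the $\theta_i$ with $i\in\Lambda$ and the $x_b$ with both ends of $b$ in $\Lambda$. Let $E_\Lambda$ be the conditional expectation, under $\mu$, given $\sum_{i\in\Lambda}\theta_i$ and all the variables not carried by $\Lambda$. We call the corresponding level sets \emph{fibers}. Put
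\[
d_b=1-E_{\{b,b+1\}},\qquad\cE_\Lambda(u)=\sum_{b\subset\Lambda}\|d_bu\|^2,\qquad\cE(u)=\sum_b\|d_bu\|^2.
\]
Lemma~\ref{l:gap} gives
\begin{equation}\label{e:poinc}
\|u-E_\Lambda u\|^2\le|\Lambda|^2\cE_\Lambda(u),\qquad\|d_bu\|\le C\ve^{-1}\|\nabla_bu\|.
\end{equation}

For small $\ve$ the derivative of a gate has a bounded inverse, so the gate is a finite covering. The transfer operator of a composition of gates, that is the adjoint in $L^2(\mu)$ of the composition operator, has the form $Qu=\sum_hw_h\,u\circ h$. Here $h$ runs over the local inverse branches and $\sum_hw_h=1$. For one gate, the weight of a preimage is the value there of
\begin{equation}\label{e:weight}
e^{r_bj+j^2}/\det DT_b=1/\partial_xf_0+\cO(\ve).
\end{equation}
Its logarithm has bounded derivatives, because $ra(r)$ is bounded with bounded derivative.

\begin{prop}\label{p:LY}
There are $n\in\mathbb N$ and $\ve_0,\eta>0$ such that, for $\ve\le\ve_0$ and all large $N$, the transfer operator $\cL$ of $\bF=F^n$ satisfies, on regular functions,
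\begin{equation}\label{e:LY}
\|\nabla\cL u\|^2\le\tfrac1{16}\|\nabla u\|^2+\eta^{-1}\big(\|u\|^2-\|\cL u\|^2\big).
\end{equation}
\end{prop}

We postpone the proof briefly. With $\|u\|_*^2=\|u\|^2+\eta\|\nabla u\|^2$, the inequality reads
\begin{equation}\label{e:star}
\|\cL u\|_*^2\le\|u\|^2+\tfrac\eta{16}\|\nabla u\|^2.
\end{equation}

\begin{proof}[Proof of Theorem~\ref{t:mix}]
We have $\cL E=E\cL=E$ and $\nabla Eu=0$. If $Eu=0$, then \eqref{e:poinc} for the whole ring gives $\|u\|\le CN\ve^{-1}\|\nabla u\|$. Hence $\|\cL u\|_*^2\le(1-c\ve^2N^{-2})\|u\|_*^2$ by \eqref{e:star}. Iterate, and absorb the remaining powers of $F$ into $v$.
\end{proof}

We also need a sector condition.

\begin{lem}\label{l:sector}
$|\mu(v\,(1-\cL)u)|\le C\cE(u)^{1/2}\cE(v)^{1/2}$ and $\|(1-\cL)u\|\le C\cE(u)^{1/2}$.
\end{lem}

\begin{proof}
Let $P_l$ be the transfer operator of the $l$-th layer, and let $E_l$ be the product of the commuting projections $1-d_b$ over the bonds of this layer. Functions in the range of $E_l$ are invariant under the layer, so $1-P_l=(1-E_l)(1-P_l)(1-E_l)$. Also $\|(1-E_l)u\|^2\le\cE(u)$. It remains to expand $1-\cL=1-P_{2n}\cdots P_1$ as a signed sum of nonempty products of the $1-P_l$.
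\end{proof}

\subsection{The local estimate}
Since $|a'|\le a$, the gate $T_b$ changes each $a_{b'}$ by a factor $1+\cO(\ve)$, and its current satisfies $|Y_{b'}j|\le C\ve^2a_b$. Therefore $DT_b$ acts by
\begin{equation}\label{e:DT}
X_b\mapsto\partial_xf_0\,X_b+\partial_x\omega_0\,Y_b+\cO(\ve),\qquad Y_{b'}\mapsto Y_{b'}+\cO(\ve)\quad(|b'-b|\le1).
\end{equation}
The errors are combinations of these four fields, and all the other fields are fixed. In particular $\|\nabla(u\circ F)\|\le C\|\nabla u\|$.

The \emph{cone} of a bond $b$ consists, for $l=1,\dots,2n$, of the gates $T_{b'}$ of the $l$-th layer of $F^n$ with $|b'-b|\le2n+1-l$. Let $Q_b$ be the transfer operator of their composition.

\begin{lem}\label{l:local}
There are $n,\ve_0,C$ such that, with $\cG^2=\sum_{|b'-b|\le2n+1}\|\nabla_{b'}u\|^2$,
\[
\|\nabla_bQ_bu\|^2\le\frac{\|\nabla_bu\|^2}{32}+\frac{\cG^2}{32(4n+3)}+C\big(\|u\|^2-\|Q_bu\|^2\big).
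\]
\end{lem}

\begin{proof}
By density we take $u\in C_c^\infty$. Write $X,Y,Q$ for $X_b,Y_b,Q_b$, and $u_h=u\circ h$. For a family indexed by the branches put $\|g_h\|_w^2=\mu(\sum_hw_hg_h^2)$. Then $\|g\circ h\|_w=\|g\|$ and
\[
\Delta^2:=\|u\|^2-\|Qu\|^2=\|u_h-Qu\|_w^2.
\]

Let $f'_k$ and $\omega'_k$ be the values of $\partial_xf_0$ and $\partial_x\omega_0$ at the $k$-th application of $T_b$ along the branch $h$, and let
\[
s_h=\sum_{k=1}^n\frac{\omega_k'}{f_k'\cdots f_n'},\qquad e_h=(X+s_hY)u_h .
\]
Then $|s_h|\le C$, uniformly in $n$, and $|\nabla_bs_h|+|\nabla_b\log w_h|\le C_n$. By \eqref{e:DT}, up to errors of size $C_n\ve$, the cone sends $X$ to $f_1'\cdots f_n'(X+s_hY)$ and $Y$ to $Y$. Its matrix on the fields $\nabla_{b'}$, $|b'-b|\le2n+1$, has an inverse bounded by $C_n$. Hence
\begin{equation}\label{e:chain}
\|Yu_h\|_w\le\|Yu\|+C_n\ve\cG,\qquad\|e_h\|_w\le\lambda^{-n}\|Xu\|+C_n\ve\cG,\qquad\|Xu_h\|_w\le C_n\cG .
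\end{equation}

Fix $\delta>0$, take $\beta$ from Lemma~\ref{l:trans}, and let $n$ be large. Along a branch the slow variables move by $\cO(n\ve)$, and only $T_b$ moves $x_b$. So the successive preimages of $x_b$, and by \eqref{e:weight} their weights, are within $C_n\ve$ of those of the frozen map. For small $\ve$, Lemma~\ref{l:trans} gives
\begin{equation}\label{e:noconc}
\sum_{h:\,|s_h-t|\le\beta}w_h\le2\delta\qquad\text{for all }t\in\bR .
\end{equation}

Let either $t_h\equiv1$ or $t_h=s_h$. We expand $\|\sum_hw_ht_hYu_h\|^2$ as a sum over pairs $h,h'$. We split each term using the factor $\chi(s_{h'}-s_h)$, where $\chi$ is smooth and even, $0\le\chi\le1$, $\chi=0$ on $[-\beta/2,\beta/2]$ and $\chi=1$ outside $[-\beta,\beta]$. By \eqref{e:noconc}, the part with $1-\chi$ is at most $C\delta\|Yu_h\|_w^2$. For the other part we use the identity
\[
(s_{h'}-s_h)\,Yu_h\,Yu_{h'}=\big(Xu_h\,Yu_{h'}-Yu_h\,Xu_{h'}\big)-e_hYu_{h'}+e_{h'}Yu_h .
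\]
The last two terms contribute at most $C\beta^{-1}\|e_h\|_w\|Yu_h\|_w$. As $X$ and $Y$ commute, the bracket equals
\[
X\big((u_h-u_{h'})Yu_{h'}\big)-Y\big((u_h-u_{h'})Xu_{h'}\big).
\]
Its coefficient is $w_hw_{h'}t_ht_{h'}\chi(s_{h'}-s_h)/(s_{h'}-s_h)$, which is bounded by $C_nw_hw_{h'}$ together with its derivatives along $X,Y$. The sums over all pairs are globally defined, and $X,Y$ have bounded divergence with respect to $\mu$. We may thus integrate by parts, and the bracket contributes at most $C_n\Delta\cG$. With \eqref{e:chain},
\begin{equation}\label{e:cancel}
\Big\|\sum_hw_ht_hYu_h\Big\|^2\le C(\delta+\beta^{-1}\lambda^{-n})\|\nabla_bu\|^2+C_n(\ve\cG^2+\Delta\cG).
\end{equation}

Finally, since $\sum_hw_h=1$,
\[
\nabla_bQu=\sum_hw_h\,(e_h-s_hYu_h,\ Yu_h)+\sum_h(\nabla_bw_h)(u_h-Qu).
\]
The second sum has norm at most $C_n\Delta$, and the first is controlled by \eqref{e:chain} and \eqref{e:cancel}. Choose $\delta$ small, then $n$ large, then $\ve_0$ small, and apply Young's inequality to $\Delta\cG$.
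\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:LY}]
A gate which precedes a gate of a cone and shares a variable with it belongs to the cone. So, if $b_1,\dots,b_k$ are at mutual distance at least $4n+3$, their cones can be applied first: $\cL=RQ_{b_k}\cdots Q_{b_1}$. Put $u_0=u$ and $u_i=Q_{b_i}u_{i-1}$.

The transfer operator of $T_{b'}$ is a contraction of $L^2$, and it commutes with $\nabla_b$ when $|b-b'|\ge2$. Hence $\|\nabla_{b_i}\cL u\|\le\|\nabla_{b_i}u_i\|$, and $\|\nabla_{b'}u_{i-1}\|\le\|\nabla_{b'}u\|$ for $|b'-b_i|\le2n+1$. Apply Lemma~\ref{l:local} to $u_{i-1}$ and sum over $i$. The last terms telescope to at most $C(\|u\|^2-\|\cL u\|^2)$. The bonds can be partitioned into at most $8n+6$ such families, and summing over these gives \eqref{e:LY}.
\end{proof}

\section{The corrector}\label{s:corr}

From now on time is counted in iterates of $\bF$. Let $J_b^m$ be the total current through the bond $b$ under $\bF^m$. Writing $G_i=G(i/N)$, we have
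\begin{equation}\label{e:cons}
\sum_iG_i(\theta_i\circ\bF^m-\theta_i)=\sum_b(G_{b+1}-G_b)J_b^m .
\end{equation}

\subsection{Formal sums}
A function on the infinite chain is \emph{local} if it depends on finitely many variables. We also regard it as a function on every large ring. Let $\tau$ be the shift by two sites, $\tau\theta_i=\theta_{i+2}$, and let $\tilde v(\rho)=\mu_\rho(v)$. We use two classes of local functions:
\begin{itemize}
\item $\cA$, those which are bounded and $C^1$ with bounded derivatives;
\item $\cC_0$, those in $L^2(\mu)$ with $\tilde v\equiv0$.
\end{itemize}
By uniqueness of the Laplace transform, $v\in\cC_0$ means that $E_\Lambda v=0$ whenever $\Lambda$ carries the variables of $v$. Both classes are preserved by $\cL$ and by composition with $\bF$. The current of one gate is the increment of $\theta_{b+1}$ under it, so $J_b^m\in\cA\cap\cC_0$.

Consider the formal sums
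\[
\zeta=p\,\Theta+\sum_{j\in\bZ}\tau^jg,\qquad\Theta=\sum_{i\in\bZ}i\,\theta_i,\qquad p\in\bR,\ g\in\cA .
\]
We call $p=p(\zeta)$ the \emph{slope}. The functions $d_b\zeta$ and $\nabla_b\zeta$ are well defined and local. For $v\in\cC_0$ the pairing $[\zeta,v]=p\sum_ii\mu(\theta_iv)+\sum_j\mu(v\,\tau^jg)$ is a finite sum. Put
\[
\|\zeta\|_0^2=\sum_{b=0,1}\|d_b\zeta\|^2,\qquad\|\zeta\|_1^2=\sum_{b=0,1}\|\nabla_b\zeta\|^2,\qquad\|v\|_{-1}=\sup_{\|\zeta\|_0\le1}[\zeta,v].
\]
By \eqref{e:poinc}, $\|\zeta\|_0\le C\|\zeta\|_1$, and $\|v\|_{-1}\le C_\Lambda\|v\|$ if $\Lambda$ carries the variables of $v$. For $h\in\cA$ we have
\begin{equation}\label{e:slope}
[\zeta,\theta_2-\theta_0]=2p,\qquad[\zeta,\tau h-h]=2p\,\tilde h'(0).
\end{equation}
In particular $|p|\le C\|\zeta\|_0$.

Translating all the $\theta_i$ by $\rho$ relates $\mu_\rho$ to $\mu$ and commutes with $\nabla_b$ and $E_\Lambda$. It turns the gate into one satisfying (A0)--(A2) with the same constants. So each construction below can be made at any density $\rho$, with uniform constants. We put $v_\rho(x,\theta)=v(x,\theta+\rho)$ and $\|v\|_{-1,\rho}=\|v_\rho\|_{-1}$. Finally, let
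\[
J^m=J_0^m+J_1^m,\qquad q_m=\frac1m\cL^mJ^m=\frac1m\sum_{k=1}^m\cL^kJ^1,\qquad\sD_m(\rho)=\frac1{4m}\sum_j\mu_\rho(J^m\,\tau^jJ^m).
\]

\begin{prop}\label{p:corr}
There is a continuous function $\sD$, with $c\le\sD\le C$, such that
\[
|\sD_m(\rho)-\sD(\rho)|+\|q_m-\sD(\rho)(\theta_2-\theta_0)\|_{-1,\rho}
\]
is bounded uniformly in $m,\rho$, and tends to zero as $m\to\infty$, locally uniformly in $\rho$.
\end{prop}

Since $\mu_\rho(\mathcal J_{nm}^2)=2mN\sD_m(\rho)$ for large $N$, and one iterate of $F$ contributes $\cO(\sqrt N)$ in $L^2$, the limit in Theorem~\ref{t:GK} exists and $D_\ve=\sD/n$.

\subsection{Proof of Proposition~\ref{p:corr}}
Guided by \eqref{e:cons}, we define
\[
\cL\zeta=p\,\Theta+\sum_j\tau^j(\cL g-p\cL J^1),\qquad B(\zeta,\zeta')=[\zeta',\ p\cL J^1+g-\cL g],
\]
and $\cM_m=\frac1m\sum_{k<m}\cL^k$. Then $B(\cM_m\Theta,\zeta')=[\zeta',q_m]$.

To transfer estimates from the ring, let $G(y)=\sqrt2\sin(2\pi y)/(2\pi)$, so that $|G'|_2=1$, and set
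\[
u_\zeta=\sqrt{2/N}\Big(pN\sum_iG_i\theta_i+\sum_{j<N/2}G'(2j/N)\,\tau^jg\Big).
\]
By \eqref{e:cons}, $\cL^ku_\zeta-u_{\cL^k\zeta}$ is a sum of $\cO(N)$ translates of finitely many elements of $\cA\cap\cC_0$, with coefficients $\cO(N^{-3/2})$. Its gradient and its product with any $u_{\zeta'}$ tend to zero. Hence, as $N\to\infty$,
\[
\cE(u_\zeta)\to\|\zeta\|_0^2,\qquad\|\nabla\cL^ku_\zeta\|\to\|\cL^k\zeta\|_1,\qquad\mu\big(u_{\zeta'}(1-\cL^m)u_\zeta\big)\to mB(\cM_m\zeta,\zeta').
\]
We obtain the following five relations:
\begin{align}
|B(\zeta,\zeta')|&\le C\|\zeta\|_0\|\zeta'\|_0,\label{e:a}\\
\|\zeta\|_1^2&\le CB(\zeta,\zeta)+C\|\zeta-\cL\zeta\|_1^2,\label{e:b}\\
\textstyle\sum_{k\le m}\|\cL^k\zeta\|_1^2&\le Cm\|\zeta\|_1^2,\label{e:c}\\
mB(\cM_m\zeta,\zeta')&=-[\zeta,\ p'J^m+g'\circ\bF^m-g'],\label{e:d}\\
B(\cM_m\Theta,\Theta)&=\lim_N\tfrac1{2m}\|u_\Theta\circ\bF^m-u_\Theta\|^2=2\sD_m .\label{e:e}
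\end{align}
Indeed, \eqref{e:a} is Lemma~\ref{l:sector}, and the last two follow by duality. For the others note that $\|u\|^2-\|\cL^mu\|^2\le2\mu(u(1-\cL^m)u)$. With $m=1$, this and \eqref{e:LY} give \eqref{e:b}, with a constant independent of $\ve$. Summing \eqref{e:LY} along the iterates and using Lemma~\ref{l:sector} gives
\[
\sum_{k\le m}\|\nabla\cL^ku\|^2\le C\|\nabla u\|^2+C\|\nabla u\|\sum_{k<m}\|\nabla\cL^ku\|,
\]
which implies \eqref{e:c}.

Let $\mathcal X$ be the Hilbert space obtained by completing the formal sums in $\|\cdot\|_1$. The objects $\cL$, $B$, $p$ and $[\cdot,v]$ extend to it by continuity. By \eqref{e:c}, $\|\cM_m\|\le C$ and $\|\cL^m\|\le C\sqrt m$ on $\mathcal X$. On a reflexive space, bounded Ces\`aro means of an operator with $\|\cL^m\|=o(m)$ converge strongly \cite[VIII.5]{DS}. So $\cM_m\Theta$ converges to a fixed point $\zeta_*$ of $\cL$, of slope one. This is the corrector.

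By \eqref{e:e}, $\sD_m\to\sD:=\frac12B(\zeta_*,\Theta)$. If $\zeta'$ is a formal sum of slope zero, then $\|u_{\zeta'}\|$ is bounded. Since $\|(1-\cL^m)u_\Theta\|\le\|u_\Theta\circ\bF^m-u_\Theta\|$, \eqref{e:e} gives $|B(\cM_m\Theta,\zeta')|\le C_{\zeta'}m^{-1/2}$. Therefore
\begin{equation}\label{e:harm}
B(\zeta_*,\zeta')=2\sD\,p(\zeta')\qquad\text{for all }\zeta'\in\mathcal X .
\end{equation}
By \eqref{e:b} we get $1=p(\zeta_*)^2\le C\|\zeta_*\|_1^2\le C\sD$. By \eqref{e:a}, \eqref{e:slope} and \eqref{e:harm}, the quantity in the proposition is at most $C\alpha_m(\rho)$, where $\alpha_m=\|\cM_m\Theta-\zeta_*\|_1$ is computed at density $\rho$.

It remains to show that $\alpha_m\to0$ locally uniformly; the continuity of $\sD$ then follows from that of $\sD_m$. Let
\[
\alpha_m'=\sup\{[\zeta,q_m]:\ p(\zeta)=0,\ \|\zeta\|_0\le1\}\le C\alpha_m .
\]
This is continuous in $\rho$, since $\rho\mapsto(q_m)_\rho$ is continuous in $L^2(\mu)$. Applying \eqref{e:b} to $\cM_m\Theta-\zeta_*$, which has slope zero, gives $\alpha_m\le C\alpha_m'+Cm^{-1/2}$. Moreover,
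\[
\cM_m\Theta-\zeta_*=\cM_m(\cM_k\Theta-\zeta_*)+\cM_m(1-\cM_k)\Theta .
\]
Hence $\alpha_m\le C\alpha_k'+Ck^{-1/2}+C_km^{-1/2}$ for all $k,m$. Given $\rho$, a large $k$ makes the first two terms small in a neighborhood of $\rho$. \qed

\section{Local equilibrium}\label{s:loc}

This section estimates averages with respect to $u^2\mu$ when $\cE(u)$ is small. It does not involve the dynamics, and it adapts arguments of \cite{GPV,Va,KL}.

\begin{lem}\label{l:mom}
Let $O=N^{-1}\sum_bv_b$, where $v_b\in\cC_0$ depends on the variables carried by $\Lambda_b=[b-R,b+R]$ and $|v_b|\le R$. If $\|u\|=1$ and $\cE=\cE(u)$, then
\[
|\mu(Ou^2)|\le C_R\sqrt{\cE/N},\qquad\mu(O^2u^2)\le C_R\frac{1+\cE}N,\qquad\mu(O^4u^2)\le C_R\Big(\frac\cE N+\frac1{N^2}\Big).
\]
\end{lem}

\begin{proof}
Let $O_b=N^{-1}\sum_{|b'-b|>2R}v_{b'}$ and $\bar u=E_{\Lambda_b}u$. Both are constant on the fibers of $\Lambda_b$, so
\[
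|\mu(v_bO_b^ku^2)|=|\mu(v_bO_b^k(u^2-\bar u^2))|\le C\cE_{\Lambda_b}(u)^{1/2}\|O_b^ku\|.
\]
As $|O-O_b|\le C/N$, summation gives
\begin{equation}\label{e:off}
\frac1N\sum_b|\mu(v_bO_b^ku^2)|\le C\sqrt{\cE/N}\,\big(\|O^ku\|+N^{-k}\big).
\end{equation}
The three claims follow in turn by taking $k=0,1,3$. For the last one use $|O|\le R$ and $|O^3-O_b^3|\le CN^{-1}(O^2+N^{-2})$.
\end{proof}

In the next two lemmas, $u=u_N$ and $G=G_N$ are sequences with
\begin{equation}\label{e:KM}
\|u\|=1,\qquad\cE(u)\le K/N,\qquad\mu(|\pi|_2^2u^2)\le M,\qquad\|G\|_{C^1}\le1 .
\end{equation}
Sums over $j$ run over $0\le j<N/2$, and $\pi^\kappa(y)=\kappa^{-1}\int_y^{y+\kappa}\pi$.

\begin{lem}\label{l:repl}
For $v\in\cA$ and small $\kappa>0$,
\[
\limsup_N\Big|\frac2N\sum_jG(2j/N)\,\mu(u^2\tau^jv)-\mu\big(u^2\langle G,\tilde v(\pi^\kappa)\rangle\big)\Big|\le C_{v,K,M}\,\kappa^{1/4}.
\]
\end{lem}

\begin{proof}
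Let $\Lambda=[i,i+\ell)$ be centered at $2j$, and let $\bar\theta_i$ be the mean of $\theta$ over $\Lambda$. As in the previous proof, replacing $\tau^jv$ by $E_\Lambda\tau^jv$ costs $C\ell\,\cE_\Lambda(u)^{1/2}$, whose average over $j$ tends to zero. On a fiber, the $\theta_k$ have the law of $\bar\theta_i+\xi_k-\bar\xi_i$, with $\xi_k$ independent standard normal variables. Hence $E_\Lambda\tau^jv=\tilde v(\bar\theta_i)+\cO(\ell^{-1/2})$.

We now compare $\bar\theta_i$ with $\bar\theta_{i+k}$, for $\ell\le k\le\kappa N$. Truncating the $\theta$'s at $\pm R$ costs $CM/R$ on average. Let $\hat\theta$ denote the truncated variables. For distinct $i',i''\in\Lambda$, the product $(\hat\theta_{i'}-\hat\theta_{i'+k})(\hat\theta_{i''}-\hat\theta_{i''+k})$ is odd under the exchange $S$ of $\theta_{i'}$ and $\theta_{i'+k}$. So its integral against $u^2\mu$ is at most $CR^2\|u\circ S-u\|$. Writing $S$ as a product of $2k-1$ adjacent exchanges gives $\|u\circ S-u\|\le4\sum_{i'\le b<i'+k}\|d_bu\|$, whose average over $i'$ is at most $4\kappa\sqrt K$. Thus
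\[
\frac1N\sum_i\mu\big(|\bar\theta_i-\bar\theta_{i+k}|\,u^2\big)\le CM/R+CR\big(\ell^{-1}+\kappa\sqrt K\big)^{1/2}.
\]
If $|Ny-i|\le\ell$, the average of $\bar\theta_{i+k}$ over $k$ is $\pi^\kappa(y)+\cO(N^{-1/2}|\pi|_2)$. Since $\tilde v$ is Lipschitz, we conclude by taking $R=\kappa^{-1/4}$ and letting $N\to\infty$, then $\ell\to\infty$.
\end{proof}

The next sum has no normalizing factor.

\begin{lem}\label{l:nongrad}
For $v\in\cA\cap\cC_0$, and with $C$ independent of $v$,
\[
\limsup_N\Big|\sum_jG(2j/N)\,\mu(u^2\tau^jv)\Big|\le C\sqrt{K(1+M)}\ \sup_\rho\frac{\|v\|_{-1,\rho}}{1+|\rho|}.
\]
\end{lem}

\begin{proof}
Let $v^\ell=\sum_{0\le j<\ell}\tau^jv$. By the first bound of Lemma~\ref{l:mom}, replacing $v$ by $v^\ell/\ell$ changes the sum by $\cO(1/N)$.

Let $\Lambda=[-\ell,3\ell]$, and let $\mu^\ell$ be the law of the variables carried by $\Lambda$, conditioned on $\sum_\Lambda\theta_i=0$. For $w\in\cC_0$ depending on the same variables as $v$, define the seminorm
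\[
s_\ell(w)=\ell^{-1/2}\sup\Big\{\mu^\ell(w^\ell g):\ \sum_{b\subset\Lambda}\mu^\ell((d_bg)^2)\le1\Big\}.
\]
For large $\ell$, the marginal of $\mu^\ell$ on a given number of variables has density at most $2$ with respect to $\mu$. So Lemma~\ref{l:gap} gives $s_\ell(w)\le C_v\|w\|$. Next, summing the translates of the decomposition in Lemma~\ref{l:var} gives $w^\ell=\sum_bd_b\eta_b$. The $\eta_b$ are bounded in $L^2$, and all but a bounded number of the nonzero ones are translates of the two functions in that lemma. Hence $\limsup_\ell s_\ell(w)\le2\|w\|_{-1}$. The family $\{v_\rho\}_{\rho\in\bR}$ is bounded and equi-Lipschitz, so precompact in $L^2(\mu)$. Therefore
\[
s_\ell(v_\rho)\le2\|v\|_{-1,\rho}+o(1)\quad\text{as }\ell\to\infty,\text{ uniformly in }\rho .
\]

Let $\bar\theta$ be the mean over $\Lambda$. Expanding $u^2$ around $E_\Lambda u$ on each fiber,
\[
|\mu(u^2v^\ell)|\le2\sqrt\ell\,\|s_\ell(v_{\bar\theta})\,u\|\,\cE_\Lambda(u)^{1/2}+C_{v,\ell}\,\cE_\Lambda(u).
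\]
Over the translates of $\Lambda$ we have $\sum\cE_\Lambda(u)\le C\ell K/N$ and $\sum\mu((1+\bar\theta^2)u^2)\le N(1+M)$. Sum, apply the Schwarz inequality, divide by $\ell$, and let $N\to\infty$, then $\ell\to\infty$.
\end{proof}

\section{One block estimate}\label{s:one}

For a profile $\phi$ let $\psi_\phi=\exp\sum_i(\phi_i\theta_i-\phi_i^2/2)$, so that $\nu=\psi_{\rin}\mu$. By \eqref{e:cons},
\[
\cL_\phi u:=\psi_\phi^{-1/2}\cL(\psi_\phi^{1/2}u)=\cL(e^{-V_\phi}u),\qquad V_\phi=\tfrac12\sum_b(\phi_{b+1}-\phi_b)J_b^1 .
\]
Put $c_0=(\log2)/(n\|\omega\|_\infty)$. We call a smooth $\phi$ \emph{admissible} if $\int|\phi'|\le c_0/\ve$. In this case $e^{2|V_\phi|}\le2$.

\begin{lem}\label{l:crude}
If $\phi$ is admissible, $\|\phi'\|_\infty\le R$ and $N\ge N(R)$, then
\[
\|\cL_\phi u\|_*^2\le(1+C_R/N)\|u\|^2+\tfrac\eta2\|\nabla u\|^2.
\]
\end{lem}

\begin{proof}
Let $w=e^{-V_\phi}u$. Since $|\nabla V_\phi|^2\le C/N$, we have $\|\nabla w\|^2\le4\|\nabla u\|^2+C\|u\|^2/N$. Since $e^{-2V_\phi}\le1-2V_\phi+CV_\phi^2$, Lemma~\ref{l:mom} gives $\|w\|^2\le(1+C/N)\|u\|^2+\frac\eta4\|\nabla u\|^2$. Now apply \eqref{e:star} to $w$.
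\end{proof}

Over $N^2$ steps this loses a factor $e^{CN}$. We reduce the loss to $e^{\delta N}$ by inserting a weight.

For $A\in\mathbb N$, let $\Phi_A$ be the primitive, vanishing at $0$, of $\sD$ times a continuous cutoff with values in $[0,1]$, equal to one on $[-A,A]$. Put
\[
h_A=\Phi_A\big((\theta_1+\dots+\theta_A)/A\big)\in\cA,\qquad\Psi_A=\tilde h_A .
\]
Then $\Psi_A$ is smooth, and bounded with all its derivatives. Moreover $0\le\Psi_A'\le\sup\sD$, and $\Psi_A\to\Phi$ locally in $C^1$, where $\Phi(\rho)=\int_0^\rho\sD$. By Proposition~\ref{p:corr} and \eqref{e:slope},
\[
\Delta_{k,A}:=\sup_\rho\frac{\|q_k-(\tau h_A-h_A)\|_{-1,\rho}+|\sD_k(\rho)-\Psi_A'(\rho)|}{1+|\rho|}\to0\quad\text{as }k,A\to\infty .
\]
Define
\[
W_\phi=\int_\bT\big[\phi''\,\Psi_A(\pi^\kappa)+(\phi')^2\,\Psi_A'(\pi^\kappa)\big]dy .
\]
Given $M$, let $\chi$ be a smooth function of $|\pi|_2^2$ with values in $[0,1]$, equal to one on $\{|\pi|_2^2\le M\}$ and to zero on $\{|\pi|_2^2\ge M+1\}$. Since $Y_b|\pi|_2^2=2\ve a_br_b/N$, we have $|\nabla\chi|^2\le C/N$.

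\begin{prop}\label{p:block}
Let $\mathcal K$ be a $C^3$-bounded set of admissible profiles and let $M,\delta>0$. If $m$ and $A$ are large enough, then $\kappa$ small enough, then $N$ large enough, we have for all $\phi\in\mathcal K$ and regular $u$
\[
\big\|\cL_\phi^m\big(\chi\,e^{-mW_\phi/2N}u\big)\big\|_*^2\le(1+\delta m/N)\,\|u\|_*^2 .
\]
\end{prop}

\begin{proof}
Suppose that the bound fails along a sequence $N\to\infty$, with $\|u\|_*=1$. In this proof $C$ does not depend on $m,A,\kappa$, while $\cO(\cdot)$ and $o(\cdot)$ may. Put $W=W_\phi$, $w_0=\chi e^{-mW/2N}u$ and $w_k=\cL_\phi^kw_0$.

\emph{Step 1: the gradients are small.} On the support of $\chi$ we have $|W|\le C$, so $\|w_0\|^2+\frac{2\eta}3\|\nabla w_0\|^2\le1+Cm/N$. Iterating Lemma~\ref{l:crude},
\[
1<\|w_m\|_*^2\le1+\frac{Cm}N-\frac\eta6\sum_{k<m}\|\nabla w_k\|^2 .
\]
Thus $\sum_{k<m}\|\nabla w_k\|^2\le Cm/N$, and by the same lemma $\|w_k\|=1+\cO(1/N)$ for $k<m$.

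Fix a small $\beta>0$, to be chosen before $m$. There is $k\in[(1-\beta)m,m)$ with $\|\nabla w_k\|^2\le C/(\beta N)$, and we may assume it independent of $N$. By Lemmas~\ref{l:sector} and~\ref{l:mom}, $\|w_{l+1}-w_l\|=\cO(N^{-1/2})$ for $l<m$. So $v=w_k/\|w_k\|$ satisfies $\|v-w_0\|\to0$. On the support of $v$ we have $|\pi|_2=\cO(1)$. Hence $v$ satisfies \eqref{e:KM} with constants $C/\beta$ and $M+2$, and
\begin{equation}\label{e:same}
\mu(Wv^2)=\mu(Ww_0^2)+o(1).
\end{equation}

\emph{Step 2: expansion.} Let $O=\sum_b(\phi_{b+1}-\phi_b)J_b^k$ and $\hat v=v\circ\bF^k$. By duality and the Schwarz inequality,
\[
\|w_k\|^2=\mu\big(w_0\,e^{-O/2}\hat v\big)^2\le\|w_0\|^2\,\mu(e^{-O}\hat v^2).
\]
We have $\cE(\hat v)=\cO(1/N)$. So Lemma~\ref{l:mom} gives $\mu(|O|^3\hat v^2)=\cO(N^{-3/2})$. By \eqref{e:off}, the pairs of bonds at distance greater than $2R$ contribute $\cO(N^{-3/2})$ to $\mu(O^2\hat v^2)$, where $R$ is as in that lemma. Moving $\bF^k$ back by duality, we get
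\[
\mu(e^{-O}\hat v^2)=1-\frac kN\sum_j\phi'(\tfrac{2j}N)\,\mu(v^2\tau^jq_k)+\frac1{2N^2}\sum_j\phi'(\tfrac{2j}N)^2\mu(v^2\tau^jg)+o(N^{-1}).
\]
Here $g=\sum_{b=0,1}\sum_{|b'-b|\le2R}\cL^k(J_b^kJ_{b'}^k)$, so that $\tilde g=4k\sD_k$. In the linear term, the error made in replacing differences of $\phi$ by derivatives is $\cO(N^{-2})$, by the first bound of Lemma~\ref{l:mom}.

By Lemma~\ref{l:nongrad} we may replace $q_k$ by $\tau h_A-h_A$. Summation by parts turns the linear term into $2kN^{-2}\sum_j\phi''(2j/N)\mu(v^2\tau^jh_A)+\cO(N^{-2})$. Lemma~\ref{l:repl} now applies to both sums, and gives
\[
\mu(e^{-O}\hat v^2)\le1+\frac kN\big[\mu(Wv^2)+\mathrm{err}\big],\qquad\mathrm{err}=C\beta^{-1/2}\Delta_{k,A}+C_{m,A,\beta}\,\kappa^{1/4}+o(1).
\]

\emph{Step 3: conclusion.} We use Lemma~\ref{l:crude} for the last $m-k\le\beta m$ steps. With \eqref{e:same},
\[
\|w_m\|_*^2\le\|w_0\|^2+\frac mN\mu(Ww_0^2)+\frac mN\Big[C\beta+\frac C{\beta m}+\mathrm{err}\Big].
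\]
The first two terms add up to at most $\mu(e^{mW/N}w_0^2)\le\|u\|^2\le1$. Choosing $\beta$, then $m$ and $A$, then $\kappa$, makes the bracket smaller than $\delta$ for large $N$. This is a contradiction.
\end{proof}

\section{Combining many blocks: proof of Theorem~\ref{t:hydro}}\label{s:many}

Put $\pi_t=\pi\circ\bF^{\lfloor N^2t\rfloor}$. One iterate of $F$ changes $\langle G,\pi\rangle$ by $o(1)$, uniformly in the configuration. So it suffices to prove the theorem with $\bF,\sD$ in place of $F,D_\ve$. We say that an event is \emph{typical} if its complement has $\nu$-measure at most $e^{-cN}$, for some $c>0$ and all large $N$.

\subsection{Typical orbits}

\begin{lem}\label{l:typ}
There are constants $M,C_1$ for which each of the following events is typical.
\begin{enumerate}
\item[(i)] $\sup_{t\le T}|\pi_t|_2^2\le M$.
\item[(ii)] Given a smooth $G$ and $k\in\mathbb N$: for all $0\le t_0<\dots<t_k\le T$,
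\[
\sum_{l<k}|\langle G,\pi_{t_{l+1}}-\pi_{t_l}\rangle|\le C_G,
\]
where $C_G$ does not depend on $k$.
\item[(iii)] Given a smooth $G(t,y)$: $-\int_0^T\langle G_t',\pi_t\rangle\,dt\le C_1\big(1+\int_0^T|G_t|_2^2\,dt\big)$.
\item[(iv)] Given a smooth $H(y)$, a smooth $\phi(t,y)$ with each $\phi_t$ admissible, $\delta>0$, and $A,\kappa$ as in Proposition~\ref{p:block}: for all $t\le T$,
\[
\langle H,\pi_t-\phi_t\rangle-\tfrac12|H|_2^2\le|\rin-\phi_0|_2^2+\int_0^t\big[W_{\phi_s}(\pi_s)-\langle\partial_s\phi_s,\pi_s-\phi_s\rangle\big]ds+(T+1)\delta .
\]
\end{enumerate}
\end{lem}

\begin{proof}
Note that $\|\psi_{\rin}\|_*\le e^{CN}$.

(i) By the Schwarz inequality and the invariance of $\mu$, we have $\nu(|\pi_t|_2^2>M)\le e^{CN}\mu(|\pi|_2^2>M)^{1/2}\le e^{-N}$ for large $M$. There are only $\cO(N^2)$ times. Below we may assume that (i) holds.

(ii) After scaling, $G$ is admissible. For any $s_l\in\{0,\pm1\}$, Lemma~\ref{l:crude} applied to the product of the $\cL_{s_lG}$ gives
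\[
\nu\Big(\exp\Big[-\sum_{l<N^2T}s_l\,V_G\circ\bF^l\Big]\Big)\le e^{C_GN}.
\]
Take $s_l$ constant between the times $N^2t_0,\dots,N^2t_k$ and zero elsewhere. By \eqref{e:cons} the exponent is then $\frac N2\sum_l\pm\langle G,\pi_{t_{l+1}}-\pi_{t_l}\rangle+\cO(1)$. For fixed $k$ there are polynomially many such sequences, so Markov's inequality concludes.

(iii) For $G=G_t$ let $Z=N^{-1}\sum_bG_br_b$. On the support of $\chi$ we have $Z=-N^{-1}\langle G',\pi\rangle+\cO(N^{-2})$ and $|r_b|\le C\sqrt N$. For $v=\chi u$ we may thus truncate $r_b$ symmetrically at this level in $\mu(r_bv^2)$. The truncated function has mean zero and variance at most $2$ on the fibers of $b$. Therefore
\[
|\mu(r_bv^2)|\le3\|v\|\|d_bv\|+C\sqrt N\|d_bv\|^2 .
\]
It follows that $\|e^Zv\|^2\le(1+C(1+|G|_2^2)/N)\|u\|^2+\frac\eta2\|\nabla u\|^2$ for large $N$, with $C$ independent of $G$. Also $\|\nabla(e^Zv)\|^2\le4\|\nabla u\|^2+C\|u\|^2/N$. By \eqref{e:star},
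\[
\|\cL(\chi e^Zu)\|_*^2\le\big(1+C(1+|G|_2^2)/N\big)\|u\|_*^2 .
\]
Iterate along the times $l/N^2$, starting from $\psi_{\rin}$, and apply Markov's inequality.

(iv) Let $t_l=lm/N^2$, and write $\psi_l,W_l,\cL_l$ for the objects associated with $\phi_{t_l}$. Define
\[
u_0=\psi_{\rin}\psi_0^{-1/2},\qquad u_{l+1}=\cL_l^m(\chi e^{-mW_l/2N}u_l).
\]
A Gaussian integration gives $\|u_0\|_*^2\le\exp(N|\rin-\phi_0|_2^2+o(N))$. By Proposition~\ref{p:block}, $\|u_L\|^2\le e^{\delta TN}\|u_0\|_*^2$ whenever $t=t_L\le T$.

The function $\psi_{\phi_t+H}^{1/2}$ has norm one. Writing $z_l=\bF^{lm}z$, we get
\[
\|u_L\|\ge\mu\big(u_L\psi_{\phi_t+H}^{1/2}\big)=\int\sqrt{\frac{\psi_{\phi_t+H}}{\psi_L}}(z_L)\prod_{l<L}\big(\chi e^{-mW_l/2N}\big)(z_l)\sqrt{\frac{\psi_{l+1}}{\psi_l}}(z_{l+1})\;\nu(dz).
\]
On the event (i), the logarithm of the integrand is
\[
\frac N2\Big\{\langle H,\pi_t-\phi_t\rangle-\tfrac12|H|_2^2-\int_0^t\big[W_{\phi_s}(\pi_s)-\langle\partial_s\phi_s,\pi_s-\phi_s\rangle\big]ds+o(1)\Big\}.
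\]
Here we used that, within a block, $\pi_s^\kappa$ and the smooth averages of $\pi_s$ vary by $\cO(1/N)$. For the same reason it is enough to consider the times $t_L$. Markov's inequality and a union bound over $L$ finish the proof.
\end{proof}

\subsection{Identification of the limit}
Uniqueness for \eqref{e:heat} is classical. The difference of two solutions has mean zero, and the derivative of its squared $H^{-1}$ norm is $-2\langle\Phi(\rho)-\Phi(\bar\rho),\rho-\bar\rho\rangle\le0$.

In Lemma~\ref{l:typ}, let $G,H,\phi$ range over countable $C^2$-dense sets. In (iv) take, for each integer $k$, $\delta=1/k$ and allowed values $A\ge k$, $\kappa\le1/k$. This gives a sequence of typical events. If the theorem failed, there would be orbits, along a sequence $N\to\infty$, which belong eventually to each of these events and violate the conclusion. We show that a subsequence of any such orbits converges weakly, uniformly in time, to a solution of \eqref{e:heat}. This proves existence as well.

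By (ii), for each $k$ and large $N$, the function $t\mapsto\langle G,\pi_t\rangle$ is uniformly within $C_G/k$ of a step function of variation at most $C_G$. By Helly's theorem and (i), along a subsequence $\pi_t$ converges weakly in $L^2$ to some $\rho_t$, for every $t$. By (iii), $\rho\in L^2([0,T],H^1)$.

Suppose that $t_N\to t$ and that $\pi_{t_N}$ converges weakly to $\hat\rho$. In (iv) let $N\to\infty$, then $k\to\infty$, and take the supremum over $H$. With $\alpha(s,y)=\sD(\rho_s(y))$, an integration by parts gives
\begin{equation}\label{e:rel}
\tfrac12|\hat\rho-\phi_t|_2^2\le|\rin-\phi_0|_2^2-\int_0^t\!\!\int_\bT\big[\alpha\,\phi'(\rho-\phi)'+\partial_s\phi\,(\rho-\phi)\big].
\end{equation}
By density, this holds for every smooth $\phi$ which is admissible at all times.

Choose smooth $\alpha_k\to\alpha$ almost everywhere, with $c\le\alpha_k\le C$. Let $\phi^k$ solve the linear equation $\partial_s\phi=(\alpha_k\phi')'$, starting from mollifications of $\rin$. The derivative $w=\phi'$ solves the Fokker--Planck equation $\partial_sw=(\alpha_kw)''$, which does not increase the $L^1$ norm. So $\phi^k$ is admissible.

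Let $\bar\phi$ be the weak solution of the linear equation with coefficient $\alpha$ and datum $\rin$. The difference $\phi^k-\bar\phi$ solves the $k$-th equation with source $((\alpha_k-\alpha)\bar\phi')'$. By the energy estimate, it tends to zero in $C([0,T],L^2)\cap L^2([0,T],H^1)$. For $\phi=\phi^k$, the right hand side of \eqref{e:rel} is
\[
|\rin-\phi_0^k|_2^2+\int_0^t\!\!\int_\bT(\alpha_k-\alpha)\,(\phi^k)'(\rho-\phi^k)'\longrightarrow0 .
\]
Hence $\hat\rho=\bar\phi_t$. Taking $t_N=t$ shows that $\rho=\bar\phi$, so $\rho$ solves \eqref{e:heat}. Taking arbitrary $t_N$ shows that the convergence is uniform in time. \qed

\section{Equilibrium fluctuations: proof of Theorem~\ref{t:clt}}\label{s:clt}

By translation we take $\rho=0$, and we write $\sD=\sD(0)$. For real smooth $G$ let $e_G=\psi_{\ii G/\sqrt N}$, a constant multiple of $e^{\ii\cY(G)}$. Note that $|\nabla e_G|\le C/N$. We show that
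\begin{equation}\label{e:mehler}
\|\cL^{\lfloor N^2t\rfloor}e_G-e_{G_t}\|\to0,\qquad G_t=e^{t\sD\partial_y^2}G .
\end{equation}
This suffices. Indeed, a joint characteristic function is computed by alternating powers of the contraction $\cL$ with multiplications by functions $e^{\ii\cY(H)}$, and these send $e_G$ to a multiple of $e_{G+H}$. For the limiting Ornstein--Uhlenbeck process, the semigroup sends $e_G$ exactly to $e_{G_t}$, so the two computations agree in the limit.

Fix $m$. Constants $C$ will not depend on $m$, while $\cO(\cdot)$ and $o(\cdot)$ may. By \eqref{e:star}, $\sum_k\|\nabla\cL^ke_G\|^2\le C$. So for some $k_0<m$ the sum over $k\equiv k_0\bmod m$ is at most $C/m$. For $l\le N^2t/m$ put
\[
\xi_l=e_{G_{lm/N^2}},\qquad w_l=\cL^{k_0+lm}e_G-\xi_l,\qquad v_l=\overline{w_{l+1}}\,\xi_l .
\]
Then $\|v_l\|\le C$ and $\sum_l\|\nabla v_l\|^2\le C/m$. By Lemma~\ref{l:sector}, $\|(1-\cL)e_G\|\le C/N$. Hence $\|w_0\|\to0$, and a bounded change of the exponent in \eqref{e:mehler} is harmless.

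We have $w_{l+1}=\cL^mw_l+\xi_lZ_l$, with $Z_l=(\cL^m\xi_l-\xi_{l+1})/\xi_l$. Therefore
\[
\|w_{l+1}\|^2\le\|w_l\|^2+2|\mu(v_lZ_l)| .
\]
Write $H=G_{lm/N^2}$ and $O=\sum_b(H_{b+1}-H_b)J_b^m$. As a sum of centered variables with finite range dependence, $O$ is $\cO(N^{-1/2})$ in $L^6(\mu)$. By \eqref{e:cons} and Taylor's formula, in $L^2$,
\[
Z_l=-\ii\Big[\frac{\cL^mO}{\sqrt N}+\frac{m\sD}{N^2}\cY(H'')\Big]-\Big[\frac{\cL^m(O^2)}{2N}-\frac{m\sD}{N^2}|H'|_2^2\Big]+o(N^{-2}).
\]

Let $r=q_m-\sD(\theta_2-\theta_0)$. Summing by parts, the first bracket equals $mN^{-3/2}\sum_jH'(2j/N)\tau^jr$, up to $o(N^{-2})$ and to $\cO(N)$ translates of fixed elements of $\cC_0$ with coefficients $\cO(N^{-5/2})$. By Lemma~\ref{l:var}, its product with $v_l$ is at most $CmN^{-1}(\|r\|_{-1}+o(1))\|\nabla v_l\|+o(N^{-2})$.

For the second bracket we split $O^2$ as in Lemma~\ref{l:mom}. The product of the off-diagonal part with $v_l\circ\bF^m$ is $\cO(N^{-1})\|\nabla v_l\|$. The remaining part is within $o(N^{-1})$, in $L^2$, of the constant $2m\sD_m|H'|_2^2/N$. Altogether,
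\[
|\mu(v_lZ_l)|\le C\big(\|r\|_{-1}+|\sD_m-\sD|+o(1)\big)\Big(\frac mN\|\nabla v_l\|+\frac m{N^2}\Big).
\]
By the Schwarz inequality, the sum over $l$ of the last factor is at most $C$. Letting $N\to\infty$ and then $m\to\infty$, Proposition~\ref{p:corr} gives \eqref{e:mehler}. \qed

\section{Weak coupling: end of the proof of Theorem~\ref{t:GK}}\label{s:weak}

Constants are again independent of $\ve$, and we take $\rho=0$. If $v\in\cA$ has mean zero in one variable $x_b$, integration by parts gives
\begin{equation}\label{e:fast}
|[\zeta,v]|\le\|X_b\zeta\|\,\|v\| .
\end{equation}
Let $S_{k,b}$ be the Birkhoff sum of length $k$ of the frozen pair at the bond $b$. Then $J_b^1=\ve a_bS_{n,b}+\cO(\ve^2)$, and the remainder lies in $\cC_0$. By \eqref{e:d}, \eqref{e:fast}, \eqref{e:poinc} and \eqref{e:b},
\[
2\sD=-[\zeta_*,J^1]\le C\ve\|\zeta_*\|_1,\qquad\|\zeta_*\|_1^2\le C\sD,\qquad1\le C\|\zeta_*\|_0\le C\ve^{-1}\|\zeta_*\|_1 .
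\]
Hence $c\ve^2\le\sD\le C\ve^2$, $\|\zeta_*\|_1\le C\ve$ and $\|\zeta_*\|_0\le C$.

Let a bar denote the average over all the fast variables, and put
\[
Q(\zeta,\zeta')=\tfrac14\sum_{b=0,1}\mu\big(a_b^2\,\sigma^2(\theta_b,\theta_{b+1})\,\partial_b\zeta\,\partial_b\zeta'\big).
\]
Complete with respect to $Q$ the formal sums in which $g$ is a smooth compactly supported function of finitely many $\theta_i$. The element $\bar\zeta_*$ belongs to this space, has slope one, and is bounded uniformly in $\ve$. Let $\zeta_0$ minimize $Q(\zeta,\zeta)$ among the elements of slope one. Averaging a formal sum with its shift by one site does not increase $Q$, so $Q(\zeta_0,\zeta_0)=D_0$. Since $\zeta_0$ is orthogonal to the elements of slope zero, $Q(\bar\zeta_*,\zeta_0)=D_0$ for every $\ve$. By density, it therefore suffices to show that
\begin{equation}\label{e:wk}
\ve^{-2}D_\ve-Q(\bar\zeta_*,\zeta')\to0
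\end{equation}
for each formal sum $\zeta'=\Theta+\sum_j\tau^jg$ of the above kind.

Fix $m$ and let $k=nm$. By \eqref{e:d} and \eqref{e:harm}, $2kD_\ve=-[\zeta_*,v]$, where $v=J^m+g\circ\bF^m-g$. Expand $v=\ve v_1+\ve^2v_2+\cO(\ve^3)$. All three terms lie in $\cC_0$, and the last contributes $\cO(\ve^3)$. Put $c_b=\mathbf 1_{\{0,1\}}(b)+\partial_bg$ and
\[
s_b=a_b^2\,\overline{S_{k,b}^2}=a_b^2\big(k\sigma^2(\theta_b,\theta_{b+1})+\cO(1)\big),
\]
where the last error is uniform in $k$. Then $v_1=\sum_ba_bS_{k,b}c_b$, so $|[\zeta_*,v_1]|\le C_g\ve\sqrt k$ by \eqref{e:fast}. By the same inequality, $[\zeta_*,v_2-\bar v_2]=\cO(\ve)$. Moreover,
\[
\bar v_2=\sum_b\big(\beta_bc_b+\tfrac12s_b\,\partial_bc_b\big),
\]
where $\beta_b$ is the average of the second order coefficient of $J_b^m$.

The neighboring bonds enter this coefficient linearly, through their first order currents, which have mean zero in $x_{b\pm1}$. So $\beta_b$ is the same as for an isolated gate iterated $k$ times. For that system, (A1) at second order says that $\big(\beta_b-\frac12(\partial_b-r_b)s_b\big)e^{-r_b^2/4}$ is constant along the fibers. The bracket is bounded, so it vanishes. Thus $\bar v_2=-\frac12\sum_b\partial_b^*(s_bc_b)$, and
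\[
-[\zeta_*,\bar v_2]=\tfrac12\sum_{b=0,1}\mu(s_b\,\partial_b\bar\zeta_*\,\partial_b\zeta').
\]
This differs from $2kQ(\bar\zeta_*,\zeta')$ by at most $C_g$. Dividing by $2k\ve^2$, we find that the upper limit, as $\ve\to0$, of the absolute value of \eqref{e:wk} is at most $C_gk^{-1/2}$. Since $m$ is arbitrary, \eqref{e:wk} follows. \qed

\appendix

\section{Gaussian measures: a toolbox}

We decompose $L^2(\mu)$ in two ways: by the set $I$ of bonds on which a Fourier mode in $x$ is nonzero, and by the order $k$ of the Wiener chaos in $\theta$. If $b\in I$, then $d_b=1$. Otherwise $d_b$ acts on the symmetric kernels of the $k$-th chaos as $1-\Pi_b^{\otimes k}$, where $\Pi_b$ averages the coordinates $b$ and $b+1$ of a sequence. Let $\Pi_{b,l}$ denote $\Pi_b$ acting on the $l$-th index. These projections commute, so
\begin{equation}\label{e:tens}
1-\Pi_{b,1}\le1-\Pi_b^{\otimes k}\le\sum_{l=1}^k(1-\Pi_{b,l}).
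\end{equation}
Also, $\sum_b(1-\Pi_b)$ is half the nonnegative discrete Laplacian.

\begin{lem}\label{l:gap}
The inequalities \eqref{e:poinc} hold on every fiber. The first holds also when $\Lambda$ is the whole ring.
\end{lem}

\begin{proof}
Up to translation, the slow variables on a fiber have the standard Gaussian law on $\{\sum_\Lambda\theta_i=0\}$. On this space $\sum_{b\subset\Lambda}(1-\Pi_b)\ge1-\cos(\pi/|\Lambda|)\ge|\Lambda|^{-2}$. So \eqref{e:tens} gives the first inequality.

For the second, note that $\int_r^\infty e^{-s^2/4}ds\le Ca(r)e^{-r^2/4}$ for $r\ge0$. If $g(0)=0$, integration by parts on each half line gives $\int g^2e^{-r^2/4}\le C\int|g|\,|ag'|\,e^{-r^2/4}$. Hence the variance in $r_b$ is bounded by $C\|a_b\partial_bu\|^2$. Tensorize with the Poincar\'e inequality on $\bT$.
\end{proof}

The next lemma is a dual form of Varadhan's theorem on closed forms \cite{Va}. Hermite expansions were used for a similar purpose in \cite{Sa}.

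\begin{lem}\label{l:var}
Let $v\in\cC_0$ and $\delta>0$. Then $v$ is a finite sum $\sum_bd_bv_b$, with $v_b$ local and in $L^2(\mu)$, such that the two functions $\eta_p=\sum_j\tau^{-j}v_{2j+p}$, $p=0,1$, satisfy
\[
\|\eta_0\|^2+\|\eta_1\|^2\le(\|v\|_{-1}+\delta)^2 .
\]
\end{lem}

\begin{proof}
Some decomposition exists by Lemma~\ref{l:gap}. For any decomposition, $[\zeta,v]$ is the product in $L^2(\mu)^2$ of $\eta=(\eta_0,\eta_1)$ with $d\zeta=(d_0\zeta,d_1\zeta)$. Let $\mathcal Z$ be the space of the $\eta$ which come from decompositions of zero. The infimum of $\|\eta\|$ over the decompositions of $v$ is the norm of the projection of any such $\eta$ on $\mathcal Z^\perp$. So it is enough to show that each $\xi\in\mathcal Z^\perp$ is a limit of elements $d\zeta$. By density we may allow any local $g\in L^2(\mu)$ in $\zeta$.

Set $\xi_{2j+p}=\tau^j\xi_p$. Then $L(\sum_bd_bv_b)=\sum_b\mu(\xi_bv_b)$ defines a $\tau$-invariant linear functional on $\cC_0$. Fixing $k$, and $I$ up to $\tau$, defines an orthogonal projection which preserves locality and commutes with $\tau$ and the $d_b$. It therefore preserves $\mathcal Z^\perp$, and we may assume that $\xi$ lies in its range.

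Suppose that $I\ne\emptyset$. Pick $b\in I$ and let $g$ be the $(I,k)$ component of $\xi_b$. For local $w$ in this component, $L(w)=L(d_bw)=\mu(gw)$. Hence $\xi_p=\sum_jd_p\tau^jg$, an orthogonal sum. By \eqref{e:tens}, $\sum_{b'}\|d_{b'}g\|^2\le(2k+|I|)\|g\|^2$, and it suffices to approximate $g$ by local functions in the same component.

Suppose that $I=\emptyset$. If $k=0$, then $\xi=0$. Otherwise $L$ acts on finitely supported symmetric kernels with zero sum. So it is given by a symmetric function $\varphi$ on $\bZ^k$, and we normalize it so that $\xi_b$ has kernel $(1-\Pi_b^{\otimes k})\varphi$. By \eqref{e:tens}, the lattice gradient of $\varphi$ descends to a square summable field on $\Gamma=\bZ^k/\bZ(2,\dots,2)$, with norm comparable to $\|\xi\|$.

If $k=1$, then $\varphi$ is linear plus $2$-periodic, so $\xi$ is itself of the form $d\zeta$. If $k\ge2$, the function $\varphi(\cdot+(2,\dots,2))-\varphi$ is constant and square summable on the infinite group $\Gamma$, hence zero. So $\varphi$ is defined on $\Gamma$. Since its gradient is curl free, the Fourier transforms of the components have the form $(e^{\ii t_l}-1)\hat\varphi(t)$, for one measurable $\hat\varphi$. The trivial character has Haar measure zero. Cutting off $\hat\varphi$ near it approximates the gradient by gradients of square summable functions, hence of finitely supported ones. After symmetrization, these functions are the kernels of sums $\sum_j\tau^jg$, with $g$ a local polynomial.
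\end{proof}

\section{Transversality}

For a frozen pair $(f,\omega)$ let $\nu_{n,x}$ be the law of
\[
\frac{(\sum_{k<n}\omega\circ f^k)'(y)}{(f^n)'(y)},
\]
where $y\in f^{-n}(x)$ is chosen with probability $1/(f^n)'(y)$. The following is a uniform version of the dichotomy between transversality and cohomology in \cite{Ts,BE}; compare \cite[Appendix B]{DL18}.

\begin{lem}\label{l:trans}
For each $\delta>0$ there are $\beta>0$ and $n_0$ such that $\nu_{n,x}([t-2\beta,t+2\beta])\le\delta$ for all frozen pairs, all $n\ge n_0$ and all $x,t$.
\end{lem}

\begin{proof}
The closure of the set of frozen pairs in $C^3$ is compact. On it, correlations decay at a uniform exponential rate. So $\sigma^2$ is continuous there, hence positive by (A2). Along a backward orbit the above slopes are bounded and converge at the rate $\lambda^{-n}$. Their limit law $\nu_x$ depends continuously on $(f,\omega,x)$. By compactness, it suffices to show that no $\nu_x$ has an atom.

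Fix a pair in the closure. We have
\[
\nu_x=\sum_{f(y)=x}\frac1{f'(y)}(A_y)_*\nu_y,\qquad A_y(s)=\frac{s+\omega'(y)}{f'(y)} .
\]
The mass of the largest atom of $\nu_x$ is upper semicontinuous in $x$. Suppose that its maximum $m_*$ is positive, and let $K_x$ be the set of atoms of mass $m_*$. The above identity gives $K_x\subset A_y(K_y)$ for every preimage $y$ of $x$. So the closed set $\{x:K_x\ne\emptyset\}$ is backward invariant, and equals $\bT$.

Since the $A_y$ contract, each $K_x$ is a single point $s(x)$. The graph of $s$ is compact, so $s$ is continuous, and $f'\cdot s\circ f=s+\omega'$. Integrating gives $\int s=0$, because $f$ has degree at least two. Hence $s=g'$ for a function $g$ on $\bT$, and $\omega-g\circ f+g$ is constant. The constant is zero, since $\int\omega=0$. This contradicts $\sigma^2>0$.
\end{proof}

\end{document}
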